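\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\hh}{\mathbf h}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dens}{dens}

\title{On the growth of polynomial Schur numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S(r)$ be the least $N$ such that every $r$-coloring of $\{1,\dots,N\}$ contains a monochromatic solution to $x-y=z^2$. We show that $\log_2\log_2S(r)=r+O(\log r)$. This removes one exponential from the upper bound of Sanders and determines the top exponent asymptotically. More generally, for every integer polynomial $P$ of degree $k\ge2$ with $P(0)=0$, the threshold for $x-y=P(z)$ lies between $\exp(ck^r)$ and $\exp(r^Ck^r)$. We also determine the minimum number of monochromatic solutions up to a factor $\exp(r^{O(1)})$.

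The proof carries the sparsity-expansion dichotomy, in the form used by Hunter and Pohoata for vector space Ramsey numbers, from subspaces to polynomial Bohr sets. In degree one, a separate construction shows that the exponent $2$ in Sanders's bound $\exp(r^{2+o(1)})$ for Rado's single equation theorem is optimal.
\end{abstract}

\section{Introduction}

For a nonzero polynomial $P\in\Z[z]$ with $P(0)=0$ and a positive integer $r$, let $S_P(r)$ be the least $N$ such that every $r$-coloring of $\{1,\dots,N\}$ contains $x,y,z$ of one color with
\begin{equation}\label{eq}
x-y=P(z),\qquad x\ne y.
\end{equation}
When $P(z)=z$ these are the Schur numbers. Their finiteness for every $P$ is a theorem of Bergelson \cite{Bergelson}, which combines the theorem of Schur with that of Furstenberg and S\'ark\"ozy.

The basic nonlinear case is $P(z)=z^2$. Here the best bounds we know of are those in \cite{SandersSquares}, and they differ by a full exponential.

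\begin{theorem}[Sanders]\label{old}
For every $r\ge1$,
\[2^{2^{r-1}}\le S_{z^2}(r)\le 2^{2^{2^{O(r)}}}.\]
\end{theorem}

The lower bound comes from coloring by intervals whose endpoints are repeatedly squared. Evidence that this coloring is close to the truth was given by Prendiville \cite{Prendiville}. He showed that for fixed $r$ and large $N$ there are always $\gg_r N^{3/2^r}$ monochromatic solutions, and a coloring by intervals attains this order. His theorem does not determine how large $N$ must be in terms of $r$.

In this paper we close the gap in Theorem \ref{old}, up to a lower order term in the top exponent, and do the same for every nonlinear $P$.

\begin{theorem}\label{main}
Let $P\in\Z[z]$ have degree $k\ge2$ and satisfy $P(0)=0$. There are $c,C>0$, depending only on $P$, such that for all $r\ge2$,
\[\exp(ck^r)\le S_P(r)\le\exp(r^Ck^r).\]
In particular, $S_{z^2}(r)=2^{2^{r+O(\log r)}}$.
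\end{theorem}

Our starting point is the argument by which Hunter and Pohoata \cite{HP} bounded off-diagonal Ramsey numbers for vector spaces. Given $r$ subsets of $\F_2^n$, they find one subspace on which each set is either sparse or has popular differences almost everywhere, and the codimension they pay is additive in the number of sets. This sparsity-expansion dichotomy originates with Chapman and Prendiville \cite{CP}. We prove a version in which the subspace is replaced by a polynomial Bohr set, and expansion means that $P(z)$ is a popular difference for almost every $z$. Each set costs one $k$-th root of the scale, as the lower bound says it must, and all other losses together amount to $\exp(r^{O(1)})$.

Since the dichotomy produces popular differences, it gives a counting statement, which contains the upper bound in Theorem \ref{main}.

\begin{theorem}\label{count}
Let $P$ be as in Theorem \ref{main}. There is $C=C(P)$ such that if $r\ge2$ and $N\ge\exp(r^Ck^r)$, then every $r$-coloring of $\{1,\dots,N\}$ has at least
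\[\exp(-r^C)\,N^{(k+1)/k^r}\]
monochromatic solutions to \eqref{eq}. Some $r$-coloring has only $O(N^{(k+1)/k^r})$.
\end{theorem}

We also consider degree one, where \eqref{eq} is a case of Rado's single equation theorem. Cwalina and Schoen \cite{CS} proved the upper bound $\exp(r^{4+o(1)})$ for every partition regular linear equation, and Sanders \cite{SandersRado} recently improved it to $\exp(r^{2+o(1)})$. The general lower bound for non-invariant equations is $\exp(\Omega(r))$ \cite{FK}, and it is suggested in \cite{SandersRado} that the exponent $2$ may be an artefact of the use of Bohr sets. It is not.

\begin{theorem}\label{linear}
For all integers $b\ge3$ and $r\ge8b$, we have $S_{bz}(r)>(3/2)^{\lfloor r/2\rfloor\lfloor r/8b\rfloor}$. Together with \cite{SandersRado}, this gives $S_{bz}(r)=\exp(r^{2+o(1)})$ for each fixed $b\ge3$.
\end{theorem}

Section \ref{overview} gives the extremal colorings and outlines the main argument. Theorem \ref{count} is proved in Section \ref{proof}, and Theorem \ref{linear} in Section \ref{lin}.

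\bigskip

{\bf Notational conventions}. We write $[N]=\{1,\dots,N\}$, $e(x)=e^{2\pi ix}$ and $\|x\|=\dist(x,\Z)$. In Sections \ref{overview} and \ref{proof} we fix $P(z)=\sum_{j=1}^kp_jz^j$ with $k\ge2$ and $p_k\ne0$, and let $m$ be the least index with $p_m\neq0$. Constants implied by $O(\cdot)$ and $\ll$ depend only on $P$. For $A\subset\Z$, let $\rho_A(u)$ be the number of pairs $x,y\in A$ with $x-y=u$. For a finitely supported probability measure $\mu$ on $\Z$, put
\[\widehat\mu(\theta)=\sum_z\mu(z)e(\theta P(z)),\qquad \Spec_\eta(\mu)=\{\theta\in\R:|\widehat\mu(\theta)|\ge\eta\}.\]
If $E\subset\R$ is measurable and periodic, $\dens(E)$ is the proportion of a period that it occupies.

\section{Proof overview for Theorem \ref{main}}\label{overview}

We begin with the standard coloring by intervals. Fix an integer $z_0\ge4$ such that $|P(z)|\ge z^k/2$ for all $z\ge z_0$. Given an integer $M_0\ge z_0$, set $M_{j+1}=\lceil M_j^k/2\rceil$, so that $M_j/2\ge(M_0/2)^{k^j}$. If $x,y,z\in[M_j,M_{j+1})$, then $|x-y|<M_j^k/2\le|P(z)|$. Hence none of these intervals contains a solution.

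Take $M_0=z_0$, and give separate colors to the integers below $z_0$ and to the intervals. This shows that $S_P(r)\ge2^{k^{r-z_0+1}}$ for $r\ge z_0$. As $S_P(r)\ge2$ always, the lower bound in Theorem \ref{main} follows. Next take $M_0=\max\{z_0,\lceil2N^{1/k^{r-1}}\rceil\}$, and use one color for $[1,M_0)$ and $r-1$ colors for the intervals. This colors all of $[N]$ with $O(M_0^{1+1/k})$ monochromatic solutions, which is the last assertion of Theorem \ref{count}.

The rest of this section is informal. Suppose a color class $A$ is dense at scale $X$. Then $P(z)\in A-A$ for most $z$ in a suitable polynomial Bohr set at scale $X^{1/k}$. If $A$ contains no solution, it must be sparse on that Bohr set, so another color is dense there, and we can repeat. After $r$ rounds no color remains.

The difficulty is that the new color is dense only \emph{relative} to a polynomial Bohr set. We could pass to a progression inside the Bohr set, but this loses a further power of the scale in each round. We could instead treat the new color as an arbitrary set of small density. But then the rank of the next Bohr set depends on the rank of the current one, and the dependence compounds over the rounds, even with the polylogarithmic bounds used in \cite{HP}.

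We therefore keep relative densities throughout. The nonlinear part of a Bohr weight turns out to be Fourier uniform on average over short windows (Lemma \ref{spectral}). The averaging matters: on a single window a quadratic phase can look linear, and so introduce new frequencies. Uniformity gives each color a spectral measure with mass at most $2$ on every small set of frequencies, however sparse the color is in $\Z$. This mass takes over the role of the maximal density in \cite{HP}. Whenever a color fails to expand, its mass grows by a constant factor, at the price of $r^{O(1)}$ new frequencies.

Several familiar ideas enter the details. Spectral measures were used for square differences by Furstenberg \cite{Furstenberg}. Lemma \ref{regularize} is a descent on dimension of the kind found in Schmidt \cite{Schmidt} and in the factorization theorem of Green and Tao \cite{GT}. Lemma \ref{cover}(i) is the usual large values argument, and controlling Fourier mass through a pseudorandom majorant is the method of \cite{GreenPrimes}.

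\section{Proof of Theorem \ref{count}}\label{proof}

The only outside input is the following pair of classical estimates of Weyl and Vinogradov; see \cite[Proposition 4.3 and Lemma 3.2]{GT}.

\begin{lemma}\label{weyl}
There is $C=C(k)$ such that the following hold for $0<\delta\le1/2$.
\begin{enumerate}
\item[(i)] If $|\E_{n\in[M]}e(\alpha_1n+\dots+\alpha_kn^k)|\ge\delta$, then some positive integer $b\le\delta^{-C}$ satisfies $\|b\alpha_j\|\le\delta^{-C}M^{-j}$ for all $j\in[k]$.
\item[(ii)] Let $M\ge\delta^{-C}$ and $0<\gamma\le\delta^C$. If $\alpha n$ lies in a fixed arc of $\R/\Z$ of length $\gamma$ for at least $\delta M$ values $n\in[M]$, then some positive integer $b\le\delta^{-C}$ satisfies $\|b\alpha\|\le\gamma\delta^{-C}/M$.
\end{enumerate}
\end{lemma}

Here is the dichotomy that we will prove.

\begin{proposition}\label{dichotomy}
There are $C_0,R_0$, depending only on $P$, with the following property. Let $R\ge\max\{r,R_0\}$ be an integer, let $N\ge\exp(R^{C_0+1}k^r)$, and let $A_1,\dots,A_r\subset[N]$. Then there is a probability measure $\nu$ on $[N]$, with $\nu(z)\le\exp(R^{C_0})N^{-1/k^r}$ for every $z$, such that each $i\in[r]$ satisfies one of the following:
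\begin{itemize}
\item (Sparsity): $\nu(A_i)<1/R$;
\item (Expansion): $\nu(D_i)>1-1/R$, where
\[D_i=\{z:\rho_{A_i}(P(z))\ge\exp(-R^{C_0})N^{1/k^{r-1}}\}.\]
\end{itemize}
\end{proposition}

Theorem \ref{count} is deduced from it in Subsection \ref{deduce}. From now on $R$ is sufficiently large in terms of $P$, and we set
\[B=\exp(R^{15}),\qquad K_1=B^R,\qquad \Lambda=\exp(R^{C_1}),\qquad K_2=\Lambda^{R^2},\]
\[G_t=R^{30t},\qquad H_t=R^{16}G_t,\qquad H=H_{R^3}.\]
The constant $C_1=C_1(P)\ge30$ is fixed in the proof of Proposition \ref{round}. A \emph{frequency tuple} is a vector $\Theta=(\theta_1,\dots,\theta_D)\in\R^D$ with $0\le D\le R^{11}$. For such $D$, both $(DH)^D$ and $(2H+1)^{kD}$ are at most $B$.

\subsection{Progressions and Bohr measures}

A \emph{progression} is a pair $I=(q,X)$, with $q$ a positive integer and $X>0$ real. We also write $I$ for the set $q\Z\cap[1,X]$, and call it \emph{long} if $|I|\ge(qK_2)^R$. A \emph{refinement} of $I$ is a progression $I'=(bq,X/T)$, with $b$ a positive integer and $T\ge1$. Its \emph{cost} is $bT$. Costs multiply under repeated refinement.

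A \emph{gauge} assigns to every progression $I=(q,X)$ a function on $\R$ of the form
\[|\vartheta|_I=\lambda X^{a'}\dist(\vartheta,c^{-1}q^{-a}\Z),\]
where $\lambda>0$ and the positive integers $a,a',c$ do not depend on $I$. This function is even and subadditive. For $I'=(bq,X/T)$ it satisfies
\begin{equation}\label{refine}
|\vartheta|_{I'}\le\frac{|b\vartheta|_I}{bT}\le\frac{|\vartheta|_I}{T}.
\end{equation}
The \emph{standard gauges} are $|\vartheta|_{j,I}=X^j\dist(\vartheta,q^{-j}\Z)$ for $j\in[k]$. We have $\|\vartheta z^j\|\le|\vartheta|_{j,I}$ for $z\in I$. Lemma \ref{weyl}(i) now reads as follows: if $|\E_{z\in I}e(\sum_j\alpha_jz^j)|\ge\delta$, then
\begin{equation}\label{weylgauge}
\text{some positive integer }b\le\delta^{-O(1)}\text{ has }|b\alpha_j|_{j,I}\le\delta^{-O(1)}\text{ for all }j\in[k].
\end{equation}

\begin{definition}
A frequency tuple $\Theta\in\R^D$ is \emph{$K$-regular on $I$} for a given gauge if there is a subspace $V\le\Q^D$ such that, for all $h\in\Z^D$ with $\|h\|_\infty\le H$:
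\begin{itemize}
\item if $h\in V$, then $|h\cdot\Theta|_I\le1/K$;
\item if $h\notin V$, then $|bh\cdot\Theta|_I>K$ for every positive integer $b\le K$.
\end{itemize}
\end{definition}

\begin{lemma}\label{regularize}
Let $K\ge B$, and suppose we are given $n$ pairs, each consisting of a frequency tuple and a gauge. Every progression has a refinement of cost at most $K^{6nR^{11}}$ on which all $n$ pairs are $K$-regular.
\end{lemma}

\begin{proof}
Call $h\in\Z^D$ \emph{small} if $\|h\|_\infty\le H$. For each pair we maintain a subspace $V$, initially zero, which is spanned by small vectors and satisfies the first condition. By \eqref{refine}, that condition survives refinement.

Suppose the second condition fails for some pair, with witnesses $h$ and $b$. Choose a basis $h_1,\dots,h_s$ of $V'=V+\Q h$ consisting of $h$ and small vectors of $V$. Then $|bh_l\cdot\Theta|_I\le K$ for every $l$. Apply Cramer's rule to a nonzero $s\times s$ minor of this basis. It gives a positive integer $\Delta\le(DH)^D\le K$ such that every small $h'\in V'$ satisfies $\Delta h'=\sum_ln_lh_l$ with integers $|n_l|\le K$. Hence $|b\Delta h'\cdot\Theta|_I\le DK^2\le K^3$. By \eqref{refine}, $V'$ satisfies the first condition on $(b\Delta q,X/K^4)$. This refinement costs at most $K^6$, and the subspaces can be enlarged at most $nR^{11}$ times in total.
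\end{proof}

\begin{lemma}\label{cover}
Let $\mu$ and $\pi$ be finitely supported probability measures on $\Z$.
\begin{enumerate}
\item[(i)] If $\mu\le Y\pi$ and $0<\eta\le1$, then $\Spec_\eta(\mu)$ is covered by at most $2Y/\eta^2$ translates of $\Spec_{\eta^2/2Y}(\pi)$.
\item[(ii)] If $\pi$ is uniform on a long progression $(q,X)$ and $\mu\le B^2\pi$, then
\[\dens(\Spec_{B^{-2}}(\mu))\le B^{O(1)}q^m/X^k.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose $\xi_1,\dots,\xi_n\in\Spec_\eta(\mu)$ satisfy $|\widehat\pi(\xi_l-\xi_{l'})|<\eta^2/2Y$ whenever $l\ne l'$. For suitable unimodular $\omega_l$, Cauchy--Schwarz gives
\[(n\eta)^2\le\Big|\E_{z\sim\mu}\sum_l\omega_le(\xi_lP(z))\Big|^2\le Y\,\E_{z\sim\pi}\Big|\sum_l\omega_le(\xi_lP(z))\Big|^2\le Yn+\frac{n^2\eta^2}2.\]
So $n\le2Y/\eta^2$, and a maximal such family provides the translates.

(ii) By (i), it is enough to prove the same bound for $\Spec_{B^{-7}}(\pi)$. Let $\theta$ belong to this set, and put $M=\lfloor X/q\rfloor$. By Lemma \ref{weyl}(i), there is $b\le B^{O(1)}$ with $\|bp_jq^j\theta\|\le B^{O(1)}M^{-j}$ for all $j$. Let $\xi\in[-1/2,1/2]$ be congruent to $bp_mp_kq^m\theta$ modulo $1$. The cases $j=m$ and $j=k$ give
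\[|\xi|\le B^{O(1)}M^{-m},\qquad\|q^{k-m}\xi\|\le B^{O(1)}M^{-k}.\]
As the progression is long, the first bound shows that $|q^{k-m}\xi|<1/2$. The second then gives $|\xi|\le B^{O(1)}q^m/X^k$. For each $b$ this confines $\theta$ to a set of density $B^{O(1)}q^m/X^k$, and we sum over $b$.
\end{proof}

For an integer $0\le t\le R^3$, define
\[w_t(x)=\Big(\frac{\sin\pi G_tx}{G_t\sin\pi x}\Big)^{4R^{15}}.\]
Both $w_t$ and $\sqrt{w_t}$ are powers of a normalized Fej\'er kernel. Thus they take values in $[0,1]$, and are trigonometric polynomials whose coefficients are nonnegative and sum to $1$. Their degrees are at most $d_t:=2R^{15}G_t=2H_t/R$. Also,
\begin{equation}\label{tail}
w_t(x)\le2^{-4R^{15}}\le B^{-2}\qquad\text{whenever }\|x\|\ge1/G_t.
\end{equation}

\begin{definition}
Let $I$ be long, let $\Theta$ be $K_1$-regular on $I$ for each standard gauge, and let $0\le t\le R^3$. Put
\[W(n)=\prod_{l=1}^Dw_t(\theta_ln),\qquad U(z)=\prod_{j=2}^kW(z^j),\qquad\tau=\E_{z\in I}W(z)U(z).\]
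The \emph{Bohr measure with data $(I,\Theta,t)$} is $\nu(z)=1_I(z)W(z)U(z)/(\tau|I|)$.
\end{definition}

For any progression $I$, let $\Sigma(I,\Theta,t)$ be the set of $\theta\in\R$ with the following property: for each $j\in[k]$ there is $h\in\Z^D$ with
\[\|h\|_\infty\le H_t\qquad\text{and}\qquad|p_j\theta-h\cdot\Theta|_{j,I}\le\frac1{100k}.\]
This set can only grow when we refine $I$, append entries to $\Theta$, or increase $t$.

\begin{lemma}\label{bohr}
Let $\nu$ be the Bohr measure with data $(I,\Theta,t)$.
\begin{enumerate}
\item[(i)] We have $\tau\ge1/2B$. In particular $\nu$ is well defined, and $\nu(z)\le2B/|I|$.
\item[(ii)] If $t\ge1$ and $\mu\le R\nu$ is a probability measure, then $\operatorname{Re}\widehat\mu\ge1/2$ on $\Sigma(I,\Theta,t-1)$.
\item[(iii)] Some refinement $I'$ of $I$, of cost at most $\exp(R^{O(1)})$, has $\Spec_{R^{-8}}(\nu)\subset\Sigma(I',\Theta,t)$.
\end{enumerate}
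\end{lemma}

\begin{proof}
Expand
\[W(z)U(z)=\sum_{\hh}c_{\hh}\,e\Big(\sum_{j=1}^k(h_j\cdot\Theta)z^j\Big),\]
where $\hh=(h_1,\dots,h_k)$ and $\|h_j\|_\infty\le d_t$. Here the $c_\hh$ are the Fourier coefficients of the nonnegative function $F(x)=\prod_{j,l}w_t(x_{j,l})$ on $(\R/\Z)^{kD}$. They are nonnegative and sum to $1$. The largest is $c_0$, so $c_0\ge1/B$.

Let $V_1,\dots,V_k$ be the subspaces given by regularity. Put $\Gamma=\Z^{kD}\cap(V_1\times\dots\times V_k)$ and $\kappa=\sum_{\hh\in\Gamma}c_\hh\ge1/B$. Integrating over the annihilator of $\Gamma$, we see that every coset of $\Gamma$ satisfies
\begin{equation}\label{coset}
\sum_{\hh\in\hh'+\Gamma}c_\hh=\int_{\Gamma^\perp}F(x)e(-\hh'\cdot x)\,dx\le\int_{\Gamma^\perp}F(x)\,dx=\kappa.
\end{equation}
Write $S_\theta(\hh)=\E_{z\in I}e(\sum_j(p_j\theta+h_j\cdot\Theta)z^j)$.

(i) If $\hh\in\Gamma$, then $S_0(\hh)=1+O(1/K_1)$. If $\hh\notin\Gamma$, then $|S_0(\hh)|<B^{-3}$, by \eqref{weylgauge} and regularity. Therefore $\tau\ge\kappa-2B^{-3}\ge\kappa/2\ge1/2B$.

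(ii) Let $\theta\in\Sigma(I,\Theta,t-1)$. If $z\in I$ has $\|\theta_lz^j\|<1/G_t$ for all $l$ and $j$, then
\[\|\theta P(z)\|\le k\Big(\frac1{100k}+\frac{DH_{t-1}}{G_t}\Big)\le\frac1{50}.\]
By \eqref{tail} and (i), the remaining $z$ have $\mu$-measure at most $2R/B$.

(iii) Let $\theta\in\Spec_{R^{-8}}(\nu)$. Suppose that $|S_\theta(\hh)|$ and $|S_\theta(\hh')|$ are both at least $B^{-3}$. Applying \eqref{weylgauge} to each and subtracting, we find $b\le B^{O(1)}$ with $|b(h_j-h_j')\cdot\Theta|_{j,I}\le B^{O(1)}$ for all $j$. Since $2d_t\le H$, regularity forces $\hh-\hh'\in\Gamma$. Now \eqref{coset} gives
\[R^{-8}\kappa/2\le\tau|\widehat\nu(\theta)|\le\kappa\max_\hh|S_\theta(\hh)|+B^{-3}.\]
So $|S_\theta(\hh)|\ge R^{-9}$ for some $\hh$. By \eqref{weylgauge}, there are $C=O(1)$ and $b\le R^C$ such that $|b(p_j\theta+h_j\cdot\Theta)|_{j,I}\le R^C$ for all $j$. If $I=(q,X)$, then by \eqref{refine} the progression $I'=(\lfloor R^C\rfloor!\,q,\ X/(100kR^C))$ works for every $\theta$ at once.
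\end{proof}

\subsection{The spectral measure of a relatively dense set}

To a progression $J=(q_1,X_1)$ we attach the gauges
\[|\vartheta|^J_{j,I}=X_1^{j-1}X^k\dist(\vartheta,q_1^{1-j}q^{-m}\Z)\qquad(2\le j\le k),\]
where $I=(q,X)$. They measure how much $\vartheta z^j$ changes when $z\in J$ is shifted by a multiple of $q^m$ of size at most $X^k$.

\begin{lemma}\label{spectral}
Let $\nu$ be a Bohr measure with data $(J,\Theta,t)$, where $J=(q_1,X_1)$, and let $A\subset[N]$ have $\nu(A)\ge1/R$. Let $I_0=(q_0,X_0)$ be long, with $q_1\mid q_0$ and $X_0^k\le X_1/K_2$. Suppose that $\Theta$ is $K_2$-regular on $I_0$ for each gauge attached to $J$. Put $Q=q_0^m$ and $L=\lfloor X_0^k/Q\rfloor$. Then there is a positive measure $\sigma$ on $\T=\R/Q^{-1}\Z$ with the following properties.
\begin{enumerate}
\item[(a)] For every $u\in Q\Z$, we have $0\le\int e(\theta u)\,d\sigma(\theta)\le B^4\rho_A(u)/|J|$.
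\item[(b)] We have $\sigma(\T)\le2B$, and $\sigma(E)\le2$ whenever $E\subset\T$ has $\dens(E)\le\Lambda^R/L$.
\item[(c)] There is a set $E_0\subset\T$, contained in $\Sigma((q_0,X_0/B^4),\Theta,t)$, with $\dens(E_0)\le2B^4/L$ and $\sigma(E_0)\ge1/8R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W,U,\tau$ be as in the definition of $\nu$, and put $\delta=\Lambda^{-2R}$. For $a\in J$ define functions on $[L]$, extended by zero to $\Z$, by
\[W_a(n)=W(a+Qn),\quad U_a(n)=U(a+Qn),\quad f_a(n)=1_A(a+Qn)\sqrt{W_a(n)}\,U_a(n).\]
Let $u_a=\E_{n\in[L]}U_a(n)$. For $g:[L]\to\R$ write $\widetilde g(\theta)=\sum_ng(n)e(\theta Qn)$. With $d\theta$ the Haar probability measure on $\T$, define
\[d\sigma(\theta)=\frac1{\tau L}\,\E_{a\in J}\frac{|\widetilde f_a(\theta)|^2}{u_a+B^{-2}}\,d\theta.\]
The integral in (a) equals
\[\frac1{\tau L}\,\E_{a\in J}\frac{\sum_nf_a(n)f_a(n+u/Q)}{u_a+B^{-2}},\]
which lies between $0$ and $2B^3\rho_A(u)/|J|$. This proves (a). Taking $u=0$ and using $f_a^2\le U_a$ gives $\sigma(\T)\le1/\tau\le2B$.

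We will use that each shift $Qn$ is a multiple of $q_1$ of size at most $X_1/K_2$. Consequently
\begin{equation}\label{boundary}
\big|\E_{a\in J}\E_{n\in[L]}F(a+Qn)-\E_{a\in J}F(a)\big|\le\delta\qquad\text{for all }F:\Z\to[0,1].
\end{equation}

\medskip
\emph{Uniformity of $U$.} Let $\Phi_a(\theta)=\sum_{n\in[L]}(U_a(n)-u_a)e(\theta Qn)$. We claim that
\begin{equation}\label{uniform}
\E_{a\in J}|\Phi_a(\theta)|^2\le\delta^2L^2\qquad\text{for every }\theta.
\end{equation}
The function $U$ is a convex combination of phases $e(\sum_{j=2}^k(h_j\cdot\Theta)z^j)$, and $\Phi_a$ depends linearly on $U$. So it suffices to prove \eqref{uniform} with one such phase in place of $U$. Let $V_2,\dots,V_k$ be the subspaces given by $K_2$-regularity.

The integer $(a+Qn)^j-a^j$ is a multiple of $q_1^{j-1}Q$ of size $O(X_1^{j-1}X_0^k)$. Hence, if $h_j\in V_j$, the $j$-th term of the phase at $a+Qn$ differs from its value at $a$ by $O(1/K_2)$ modulo $1$. If this happens for every $j$, we are done. Otherwise, let $j$ be the largest index with $h_j\notin V_j$, and put $\psi(z)=\sum_{i=2}^j(h_i\cdot\Theta)z^i$. The terms of higher degree are independent of $n$ up to $O(1/K_2)$. It is therefore enough to show that for every real $\xi$, including $\xi=0$,
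\[\E_{a\in J}\big|\E_{n\in[L]}e(\psi(a+Qn)+\xi n)\big|^2\le\delta^3.\]

Suppose not, and expand the square. For a proportion at least $\delta^3/2$ of the pairs $(n,n')\in[L]^2$, we have
\[\big|\E_{v\in[|J|]}\,e\big(\psi(q_1v+Qn)-\psi(q_1v+Qn')\big)\big|\ge\delta^3/2.\]
The coefficient of $v^{j-1}$ here is $j\beta(n-n')$, where $\beta=(h_j\cdot\Theta)q_1^{j-1}Q$. Since $j\ge2$, Lemma \ref{weyl}(i) gives, for each such pair, some $b\le\delta^{-O(1)}$ with
\[\|bj\beta(n-n')\|\le\delta^{-O(1)}|J|^{1-j}.\]
Fix $b$ and $n'$ for which this holds for at least $\delta^{O(1)}L$ values of $n$. As $J$ and $I_0$ are long, Lemma \ref{weyl}(ii) applies. It yields a positive integer $b'\le\delta^{-O(1)}$ with $\|b'\beta\|\le\delta^{-O(1)}|J|^{1-j}/L$. This says that $|b'h_j\cdot\Theta|^J_{j,I_0}\le\delta^{-O(1)}$. Since $\delta^{-O(1)}\le K_2$, it contradicts $h_j\notin V_j$. This proves \eqref{uniform}.

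\medskip
\emph{Proof of (b).} Let $c\in L^2(E)$ have norm $1$, and put $g(n)=\int_Ec(\theta)e(\theta Qn)\,d\theta$, so that $\sum_n|g(n)|^2=1$. By Cauchy--Schwarz,
\[\Big|\int_Ec\widetilde f_a\Big|^2=\Big|\sum_nf_a(n)g(n)\Big|^2\le\Big(\sum_nW_aU_a\Big)\Big(\sum_nU_a|g|^2\Big).\]
Writing $U_a=u_a+(U_a-u_a)$ on $[L]$, we bound the last factor by $u_a+\Delta_a$, where
\[\Delta_a^2=\iint_{E\times E}|\Phi_a(\theta-\theta')|^2\,d\theta\,d\theta'.\]
By duality, $\int_E|\widetilde f_a|^2\le(u_a+\Delta_a)\sum_nW_aU_a$. Now $\sum_nW_aU_a\le Lu_a$, and \eqref{uniform} gives $\E_a\Delta_a\le\delta L\dens(E)$. Using also \eqref{boundary}, we obtain
\[\sigma(E)\le\frac1{\tau L}\,\E_a\Big(\sum_nW_aU_a+L\Delta_a\Big)\le\frac{\tau+\delta+\delta L\dens(E)}\tau\le2.\]

\medskip
\emph{Proof of (c).} Let $E_0$ consist of the points of $\T$ within distance $B^3/X_0^k$ of some $h\cdot\Theta$ with $\|h\|_\infty\le d_t$. There are at most $B$ such $h$, so $\dens(E_0)\le2B^4/L$. If $\theta\in E_0$ is close to $h\cdot\Theta$ and $j\ge m$, then $Q^{-1}\Z\subset q_0^{-j}\Z$, whence
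\[|p_j\theta-p_jh\cdot\Theta|_{j,(q_0,X_0/B^4)}\le|p_j|/B.\]
Moreover $\|p_jh\|_\infty\le H_t$, and $p_j=0$ for $j<m$. This gives the required containment.

Let $g_a=\sqrt{W_a}$. On $[L]$ it is a linear combination of the phases $e((h\cdot\Theta)Qn)$, $\|h\|_\infty\le d_t$, with coefficients of total modulus at most $1$. The bound $|\sum_{n\in[L]}e(\xi n)|\le1/(2\|\xi\|)$ and the triangle inequality give
\[\int_{\T\setminus E_0}|\widetilde g_a|^2\le2\int_{B^3/2L}^\infty\frac{d\xi}{4\xi^2}=\frac L{B^3}.\]
The function $W_a$ has an expansion of the same kind, with coefficients whose moduli do not depend on $a$. So \eqref{uniform} gives $\E_a|\sum_{n\in[L]}(U_a-u_a)W_a|\le\delta L$. Together with \eqref{boundary}, this shows that
\[\E_a(u_a+B^{-2})\sum_ng_a(n)^2\le L(\tau+2\delta+B^{-2})\le2\tau L.\]
By \eqref{boundary} and the assumption on $A$, we also have $\E_a\sum_nf_ag_a\ge L(\tau/R-\delta)$. Apply Parseval's identity to this sum, and then Cauchy--Schwarz on $E_0$ and on its complement. Since $\sum_nf_a^2\le L$, we get
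\[L(\tau/R-\delta)\le\big(\tau L\sigma(E_0)\big)^{1/2}(2\tau L)^{1/2}+LB^{-3/2}.\]
As $\delta+B^{-3/2}\le\tau/2R$, it follows that $\sigma(E_0)\ge1/8R^2$.
\end{proof}

\subsection{The iteration}

Say that data $((q',X'),\Theta',t')$ \emph{follow} data $((q,X),\Theta,t)$ if $(q',X')$ refines $(q,X)$, the tuple $\Theta$ is an initial segment of $\Theta'$, and $t'\ge t$. Put $C_2=C_1+15$. The next proposition is one round of the argument.

\begin{proposition}\label{round}
Let $1\le s\le R$. For $i\in[s]$, let $\nu_i$ be a Bohr measure with progression $J_i$, and let $A_i\subset[N]$ have $\nu_i(A_i)\ge1/R$. Suppose that the data $((q,X),\Theta,t)$ of $\nu_s$ follow those of every $\nu_i$, that $t\le(s-1)R^2$, and that $\Theta$ has length at most $tR^8$. Suppose also that every refinement of $(q,X^{1/k})$ of cost at most $\exp(R^{C_2})$ is long.

Then one of these refinements $I'$ carries a Bohr measure $\nu$, with data $(I',\Theta',t')$ following those of $\nu_s$, such that $t'\le sR^2$, the length of $\Theta'$ is at most $t'R^8$, and
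\[\nu\big(\{z:\rho_{A_i}(P(z))\ge|J_i|/B^5\}\big)>1-1/R\qquad\text{for every }i\in[s].\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{regularize} with $K=K_2$ to the progression $(q,X^{1/k}/K_2)$, pairing the frequency tuple of each $\nu_i$ with the gauges attached to $J_i$. Call the result $I_0=(q_0,X_0)$. Lemma \ref{spectral} supplies measures $\sigma_1,\dots,\sigma_s$ on a common circle $\T$, with common parameters $Q$ and $L$. They stay fixed for the rest of the proof.

We update a progression $I$, the tuple $\Theta$, the integer $t$ and a set $\Omega\subset\T$, always keeping
\begin{equation}\label{invariant}
\Omega\subset\Sigma(I,\Theta,t).
\end{equation}
Initially $I=(q_0,X_0/B^4)$, and $\Omega$ is the union of the $s$ sets in Lemma \ref{spectral}(c). Thus $\sigma_i(\Omega)\ge1/8R^2$ for every $i$. Put $\eta=R^{-3}$. We perform the following step at most $R^2$ times.

Use Lemma \ref{regularize} to refine $I$ so that $\Theta$ is $K_1$-regular for the standard gauges. Let $\nu$ be the Bohr measure with data $(I,\Theta,t+1)$, and let
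\[Z_i=\Big\{z\in I:\int e(\theta P(z))\,d\sigma_i(\theta)<\eta\Big\}.\]
This makes sense because $Q$ divides $P(z)$ for $z\in I$. If $\nu(Z_i)<1/R$ for all $i$, stop and output $\nu$. By Lemma \ref{spectral}(a), it has the required expansion property.

Otherwise, pick $i$ with $\nu(Z_i)\ge1/R$, and let $\mu\le R\nu$ be $\nu$ conditioned on $Z_i$. Put $S=\Spec_\eta(\mu)$ and $S'=\Spec_{B^{-2}}(\mu)$, viewed as subsets of $\T$. By Lemma \ref{cover}(i), $S$ is covered by at most $R^8$ translates $\xi_l+\Spec_{R^{-8}}(\nu)$. Refine $I$ as in Lemma \ref{bohr}(iii), append the $\xi_l$ to $\Theta$, increase $t$ by one, and replace $\Omega$ by $\Omega\cup S$. The invariant \eqref{invariant} persists, since for $\theta\in\xi_l+\Spec_{R^{-8}}(\nu)$ we may give the new frequency $\xi_l$ the coefficient $p_j$. This completes the step.

During these steps $t\le sR^2\le R^3$, and $\Theta$ has length at most $tR^8\le R^{11}$. The total cost of the refinements made after $I_0$ is at most
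\[B^4\big(K_1^{6kR^{11}}\exp(R^{O(1)})\big)^{R^2}=\exp(R^{O(1)}).\]
The implied constant does not depend on $C_1$, so we may fix $C_1$ to make this cost at most $\Lambda$. Measured from $(q,X^{1/k})$, the cost is then at most $K_2^{1+6kR^{12}}\Lambda\le\exp(R^{C_2})$. In particular, all the progressions used are long.

It remains to show that the process stops. By Lemma \ref{bohr}(i) and Lemma \ref{cover}(ii), every set $S'$ that arises has density at most $B^{O(1)}\Lambda^k/L$. Hence $\Omega$ always has density at most $\Lambda^{O(1)}/L$, and Lemma \ref{spectral}(b) gives
\begin{equation}\label{mass}
\sigma_i(S')\le2\quad\text{and}\quad\sigma_i(\Omega)\le2\qquad\text{for all }i\text{ at all times.}
\end{equation}
Consider a step at which we do not stop, with $\Omega$ as it was before that step. Since $\mu$ is supported on $Z_i$, we have $\int\operatorname{Re}\widehat\mu\,d\sigma_i<\eta$. On $\Omega$ we have $\operatorname{Re}\widehat\mu\ge1/2$, by Lemma \ref{bohr}(ii). The integral of $|\widehat\mu|$ over $S'\setminus S$ is at most $2\eta$, by \eqref{mass}. Over $\T\setminus S'$ it is at most $2B\cdot B^{-2}\le\eta$. Therefore
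\[\sigma_i(S\setminus\Omega)\ge\tfrac12\sigma_i(\Omega)-4\eta\ge\tfrac14\sigma_i(\Omega).\]
So the step multiplies $\sigma_i(\Omega)$ by at least $5/4$, and decreases none of the other masses. Each mass stays between $1/8R^2$ and $2$. The process therefore stops after $O(R\log R)<R^2$ steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
Take $C_0=C_2+2$. Let $\nu_1$ be the uniform measure on $[N]$, which is the Bohr measure with progression $(1,N)$, no frequencies and $t=0$. Suppose that $\nu_1,\dots,\nu_s$ have been constructed, and that $s-1$ of the sets have been chosen and relabeled as $A_1,\dots,A_{s-1}$. If an unchosen set has $\nu_s$-measure at least $1/R$, label it $A_s$, and apply Proposition \ref{round} to obtain $\nu_{s+1}$. Otherwise, stop and set $\nu=\nu_s$. We stop with $s\le r+1$.

By induction, the progression $(q,X)$ of $\nu_s$, and every refinement allowed in the round producing it, satisfies
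\[q\le\exp((s-1)R^{C_2}),\qquad X\ge N^{1/k^{s-1}}\exp(-2R^{C_2}).\]
Here we used $1+k^{-1}+k^{-2}+\dots\le2$. Such a progression has at least $N^{1/k^{s-1}}\exp(-2R^{C_2+1})$ elements. It is long, because $N^{1/k^r}\ge\exp(R^{C_2+3})$. So every application of Proposition \ref{round} is legitimate.

The bound on $\nu(z)$ follows from Lemma \ref{bohr}(i). The unchosen sets are sparse. Each chosen set $A_i$ has $i\le r$, so
\[|J_i|/B^5\ge\exp(-R^{C_0})N^{1/k^{r-1}},\]
and the last round shows that $A_i$ expands.
\end{proof}

\subsection{From Proposition \ref{dichotomy} to Theorem \ref{count}}\label{deduce}

Apply Proposition \ref{dichotomy} to the color classes, with $R=\max\{3r,\lceil R_0\rceil\}$. Some class $A_i$ has $\nu(A_i)\ge1/r\ge3/R$. It is not sparse, so $\nu(D_i)>1-1/R$. The roots of $P$ have total measure at most $k\exp(R^{C_0}-R^{C_0+1})\le1/R$. Hence the $z\in A_i\cap D_i$ with $P(z)\ne0$ have measure at least $1/R$, and so number at least $R^{-1}\exp(-R^{C_0})N^{1/k^r}$.

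Each such $z$ gives at least $\exp(-R^{C_0})N^{1/k^{r-1}}$ solutions to \eqref{eq} in $A_i$. Since $r\ge2$, we have $R\le r^{O(1)}$, and the count in Theorem \ref{count} follows. With the colorings of Section \ref{overview}, this proves Theorems \ref{count} and \ref{main}. \qed

\section{The linear case}\label{lin}

Each step of our iteration narrows the Bohr weight in all of its frequencies at once. The same loss is the source of the exponent $2$ in \cite{SandersRado}. The following coloring shows that the loss is real: one color suffices to narrow a Bohr set of any rank by a constant factor.

\begin{proof}[Proof of Theorem \ref{linear}]
Let $D=\lfloor r/8b\rfloor$, $T=\lfloor r/2\rfloor$, $\gamma=1/4b$ and $N=\lfloor(3/2)^{DT}\rfloor$. Choose $\theta_1,\dots,\theta_D\in\R/\Z$ independently and uniformly, and put $v(x)=\max_l\|b\theta_lx\|$. For each $x\in[N]$, the probability that $v(x)\le\gamma(2/3)^T$ is $(2\gamma)^D(2/3)^{DT}<1/N$. So we can fix the $\theta_l$ in such a way that this happens for no $x\in[N]$.

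Split $\R/\Z$ into $4b$ half-open arcs of length $\gamma$. If $v(x)>\gamma$, color $x$ by the least $l$ with $\|b\theta_lx\|>\gamma$, together with the arc containing $\theta_lx$. A solution to $x-y=bz$ in such a color would give $\gamma<\|b\theta_lz\|=\|\theta_l(x-y)\|<\gamma$.

Color every other $x$ by the integer $0\le j<T$ for which $\gamma(2/3)^{j+1}<v(x)\le\gamma(2/3)^j$. If $v(z)\le\gamma$, then $v(bz)=bv(z)$. A solution in color $j$ would therefore give
\[2\gamma(2/3)^j<3v(z)\le v(bz)\le v(x)+v(y)\le2\gamma(2/3)^j.\]
Both conclusions are impossible, and we have used at most $4bD+T\le r$ colors.
\end{proof}

In $\F_p^n$, with $p$ fixed and not dividing $b$, the results of \cite[Section 4]{HP} force a monochromatic solution among the nonzero vectors once the group has size $\exp(r^{1+o(1)})$. So the finite field model and the integers have different exponents for this equation.

\section{Concluding remarks and open problems}

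Theorem \ref{main} determines $\log S_P(r)$ up to a factor $r^{O(1)}$. We have not tried to optimize this factor, and our proof does not remove it. The obvious ways to exploit arithmetic structure use up extra colors, and each color withheld from the interval construction divides $\log N$ by $k$. This suggests the following.

\begin{conj}
If $P$ has degree $k\ge2$ and $P(0)=0$, then $\log S_P(r)=\Theta(k^r)$.
\end{conj}

Among polynomials with $P(0)=0$, only one case, up to sign, now has $\log\log S_P(r)$ undetermined asymptotically. Schur's bounds give $S_z(r)=\exp(r^{1+o(1)})$, and Theorem \ref{linear} covers $bz$ for $b\ge3$. Is $S_{2z}(r)=\exp(r^{1+o(1)})$? The shells used in Section \ref{lin} fail for $x-y=2z$, because they contain solutions in which $x$ and $z$ are close and $y$ is nearly opposite to them.

It would also be interesting to extend Theorem \ref{main} to all polynomials having a root modulo every integer. We used the integer root when we made each monomial $\theta z^j$ small separately, and a different weight would be needed without it.

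\begin{thebibliography}{99}

\bibitem{Bergelson} V. Bergelson, Ergodic Ramsey theory---an update, in \emph{Ergodic theory of $\Z^d$ actions}, London Math. Soc. Lecture Note Ser. 228, 1996, 1--61.

\bibitem{CP} J. Chapman and S. Prendiville, On the Ramsey number of the Brauer configuration, \emph{Bull. Lond. Math. Soc.} 52 (2020).

\bibitem{CS} K. Cwalina and T. Schoen, Tight bounds on additive Ramsey-type numbers, \emph{J. Lond. Math. Soc.} 96 (2017), 601--620.

\bibitem{FK} J. Fox and D. J. Kleitman, On Rado's boundedness conjecture, \emph{J. Combin. Theory Ser. A} 113 (2006), 84--100.

\bibitem{Furstenberg} H. Furstenberg, Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions, \emph{J. Analyse Math.} 31 (1977), 204--256.

\bibitem{GreenPrimes} B. Green, Roth's theorem in the primes, \emph{Ann. of Math.} 161 (2005), 1609--1636.

\bibitem{GT} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540.

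\bibitem{HP} Z. Hunter and C. Pohoata, On off-diagonal Ramsey numbers for vector spaces over $\F_2$, arXiv preprint, 2023.

\bibitem{Prendiville} S. Prendiville, Counting monochromatic solutions to diagonal Diophantine equations, \emph{Discrete Anal.} (2021).

\bibitem{SandersSquares} T. Sanders, On monochromatic solutions to $x-y=z^2$, \emph{Acta Math. Hungar.} 161 (2020).

\bibitem{SandersRado} T. Sanders, On Rado's single equation theorem, arXiv:2603.18179, 2026.

\bibitem{Schmidt} W. M. Schmidt, \emph{Small fractional parts of polynomials}, CBMS Regional Conference Series in Mathematics 32, Amer. Math. Soc., 1977.

\end{thebibliography}

\end{document}
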